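\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\cF}{\mathcal F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vs}{\vskip 5pt}

\begin{document}

\title[The Weyl--Berry problem and horospheres]{The Weyl--Berry problem for Kleinian drums and expanding horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^d$ be a bounded invariant union of components of the ordinary set of a geometrically finite Kleinian group whose limit set has dimension $\delta>d-1$. We prove that the number of Dirichlet eigenvalues of $\Omega$ up to $\lambda$ is $c_d|\Omega|\lambda^{d/2}-(\kappa+o(1))\lambda^{\delta/2}$, with $\kappa>0$. For convex cocompact groups the error term saves a power, and $\kappa$ is the Hausdorff measure of the boundary times a M\"obius invariant. The two-term formula is also proved for hyperbolic Julia sets of dimension greater than one. The central step is to express a smoothed form of the second term as an integral over an expanding closed horosphere in a hyperbolic manifold of infinite volume.
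\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A bounded open set $\Omega\subset\R^d$, $d\ge2$, can be regarded as a drum clamped along its boundary. Let $\Delta_\Omega\ge0$ be its Dirichlet Laplacian, and let $N_\Omega(\lambda)$ be the number of eigenvalues not exceeding $\lambda$. Weyl's law states that $N_\Omega(\lambda)\sim c_d|\Omega|\lambda^{d/2}$, where $(2\pi)^dc_d$ is the volume of the unit ball. If $\partial\Omega$ is smooth and periodic billiard trajectories have measure zero, the next term is a negative multiple of the area of $\partial\Omega$ times $\lambda^{(d-1)/2}$, by Ivrii \cite{Iv}.

In 1979, Berry \cite{Be} proposed that a fractal boundary of dimension $\delta\in(d-1,d)$ should give
\begin{equation}\label{WB}
N_\Omega(\lambda)=c_d|\Omega|\lambda^{d/2}-(\kappa+o(1))\,\lambda^{\delta/2}\qquad\text{as }\lambda\to\infty,
\end{equation}
with $\kappa>0$ proportional to the Hausdorff measure of $\partial\Omega$.

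Some hypothesis on the boundary is necessary. Brossard and Carmona \cite{BC} showed that in general it is the Minkowski dimension that matters. Lapidus \cite{La1} proved that the remainder in Weyl's law is $O(\lambda^{\delta/2})$ whenever
\begin{equation}\label{Mink}
|\{x\in\Omega:\dist(x,\partial\Omega)\le r\}|\ll r^{d-\delta}\qquad\text{for all }r>0,
\end{equation}
and restated the conjecture in terms of Minkowski content. This version is true on the line \cite{LP1} and false in higher dimensions \cite{FV,LP2}. What remains is the problem, put forward by Lapidus in \cite{La2}, of finding the second term when the boundary is self-similar or approximately so. Limit sets of Kleinian groups and Julia sets are the basic examples of the latter kind.

The earlier instances of a fractal second term that we know of in dimension $d\ge2$ are built from simple pieces, such as cubes, balls or layers, which are disjoint or communicate through narrow openings \cite{FV,LV,LP2,MV}. For genuinely coupled domains there are bounds, asymptotics for the heat equation \cite{vdB,FLV}, and numerical experiments \cite{SW}. To our knowledge, \eqref{WB} had not been proved for any domain bounded by a fractal quasicircle.

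\vs
\noindent{\bf The second term for a Kleinian drum:}
Let $\G$ be a non-elementary geometrically finite group of M\"obius transformations of $\R^d\cup\{\infty\}$. Suppose that its limit set $\Lambda$ does not contain $\infty$. The Hausdorff dimension $\delta$ of $\Lambda$ is then less than $d$ \cite{Su2,Tu}. Let $O$ be a non-empty $\G$-invariant union of components of the complement of $\Lambda$, so that $\partial O=\Lambda$. We fix an open ball $B\supset\Lambda$ and call
$$\Omega=O\cap B$$
a {\it Kleinian drum}. If $O$ is bounded, then $\Omega=O$.

\begin{Thm}\label{main}
Every Kleinian drum with $\delta>d-1$ satisfies \eqref{WB}, with a constant $\kappa>0$ given by \eqref{kappa}.
\end{Thm}

In the absence of cusps, we recover the shape of Berry's constant and improve the error term. We write $\mathcal H^\delta$ for Hausdorff measure.

\begin{Thm}\label{power}
If in addition $\G$ is convex cocompact, there are $C,\eta>0$ such that
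$$N_\Omega(\lambda)=c_d|\Omega|\lambda^{d/2}-C\,\mathcal H^\delta(\Lambda)\,\lambda^{\delta/2}+O(\lambda^{\delta/2-\eta}).$$
The constant $C$ depends only on the M\"obius conjugacy class of $(\G,O)$.
\end{Thm}

For example, let $\G<\operatorname{PSL}_2(\mathbb C)$ be a quasi-Fuchsian closed surface group which is not Fuchsian. Then $\Lambda$ is a Jordan curve with $\delta>1$ \cite{Bo}, and Theorem \ref{power} applies to its interior.

\vs
\noindent{\bf The second term for a Julia set:}
The spectral part of the argument does not involve the group, and can be combined with other equidistribution theorems.

\begin{Thm}\label{julia}
Let $T$ be a hyperbolic rational map whose Julia set $J\subset\mathbb C$ has dimension $\delta>1$. Let $O$ be a non-empty completely invariant union of Fatou components, and $B\supset J$ an open disc. Then $\Omega=O\cap B$ satisfies \eqref{WB} with $d=2$ and $\kappa>0$.
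\end{Thm}

By \cite{Zd}, this covers the interior of the filled Julia set of $z^2+c$ whenever $c\neq0$ and there is an attracting cycle in $\mathbb C$.

\vs
\noindent{\bf The counting function and the heat trace:}
For smooth boundaries, the second term of $N_\Omega$ lies much deeper than that of the heat trace. We find that this distinction disappears once $\delta>d-1$. Put $b_\delta=\int_0^\infty e^{-u}u^{\delta/2}du$.

\begin{Thm}\label{heat}
Let $\Omega$ be any bounded open set satisfying \eqref{Mink} with $d-1<\delta<d$, and let $\kappa\in\R$. Then \eqref{WB} holds if and only if
\begin{equation}\label{HT}
\Tr e^{-t\Delta_\Omega}=(4\pi t)^{-d/2}|\Omega|-(\kappa b_\delta+o(1))\,t^{-\delta/2}\qquad\text{as }t\to0.
\end{equation}
\end{Thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item When $\Omega$ is the union of the discs of an Apollonian packing, its spectrum is a union of rescaled spectra of one disc. In that case Theorem \ref{main} can be read off from the circle count of Kontorovich and Oh \cite{KO}. For a connected drum there is no such decomposition.
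\item We do not claim that $C$ in Theorem \ref{power} is independent of the group. Nor do we treat the triadic snowflake and other boundaries with a discrete group of scales, where $\kappa$ is expected to be replaced by an oscillating function.
\end{enumerate}

\vs
\noindent{\bf Expanding horospheres and an outline of the proof:}
Kontorovich and Oh count circles by writing a smoothed count as an integral over a closed horosphere in $\G\ba\bH^3$. They show that, as the horosphere expands, this integral behaves like $y^{2-\delta}$ times an integral against the Burger--Roblin measure. We apply their idea to eigenvalues, in three steps.
\begin{enumerate}
\item The remainder in Weyl's law lies between two smoothed remainders which are local at a distance of $R$ wavelengths, up to an error $O(R^{d-1-\delta}\lambda^{\delta/2})$. Since $\delta>d-1$, it suffices to work with a large fixed $R$.
\item The local contribution at a point $x$ and a scale $r$ depends only on the magnified set $r^{-1}(O-x)=g^{-1}O$, where $g(z)=x+rz$. It therefore extends to a function on the frame bundle of $\G\ba\bH^{d+1}$. This function is Lipschitz, however rough $\Lambda$ may be.
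\item The integral over $x$ is then an integral over the horosphere at height $r$, which equidistributes as $r\to0$.
\end{enumerate}

The pointwise estimate behind the first step is due to Seeley \cite{Se}; see also Safarov \cite{Sa}. Frank and Larson \cite{FL} use a related separation of bulk and boundary layer to pass from heat traces to Riesz means on Lipschitz domains. Regarding the magnifications of a fractal as a dynamical system goes back to Furstenberg and to Bedford and Fisher \cite{BF}.

\section{Reduction to smoothed traces}\label{red}

\subsection{The local defect}
Let $\cF$ be the space of real even Schwartz functions on $\R$ whose Fourier transform has support in $(-1,1)$. For an even Schwartz function $f$ and $a\ge1$, put
$$M_a(f)=a\int_0^\infty f(s)s^{a-1}ds,\qquad \|f\|=\max_{j\le4}\,\sup_s\,(1+|s|)^{\ell}|f^{(j)}(s)|,$$
where $\ell=2d+10$. On the diagonal, the kernel of $f(\sqrt{\Delta_{\R^d}})$ equals $c_dM_d(f)$.

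Let $V$ be a bounded open set, with real orthonormal Dirichlet eigenfunctions $u_j$ and eigenvalues $\lambda_j$. Its heat kernel $p^V_t$ is at most the free kernel $p_t$. Taking $t=\tau^{-2}$ gives
\begin{equation}\label{crude}
e_V(x,\tau):=\sum_{\lambda_j\le\tau^2}u_j(x)^2\ll_d\tau^d .
\end{equation}
We define the {\it defect} by
$$t_f(V,x)=\sum_jf(\sqrt{\lambda_j})\,u_j(x)^2-c_dM_d(f)\qquad(x\in V),$$
and $t_f(V,x)=0$ for $x\notin V$.

\begin{Lem}\label{local}
Let $f\in\cF$. Then $|t_f(V,x)|\ll_d\|f\|$. Moreover $t_f(V,x)$ depends only on $V\cap B(x,1)$, and it vanishes if $B(x,1)\subset V$.
\end{Lem}

\begin{proof}
The bound follows from \eqref{crude}. Let $\hat f$ be supported in $[-t_0,t_0]$ with $t_0<1$, so that
$$f(\sqrt{\Delta_V})=\frac1{2\pi}\int_{-t_0}^{t_0}\hat f(t)\cos(t\sqrt{\Delta_V})\,dt .$$
Suppose that $x\in V$ and that $V'$ agrees with $V$ in $B(x,1)$. Let $u\in C_c^\infty(V)$ be supported sufficiently close to $x$. Dirichlet waves on an arbitrary open set travel with speed at most one. So for $|t|\le t_0$, the wave $\cos(t\sqrt{\Delta_V})u$ vanishes outside a compact subset of $B(x,1)$. It is therefore also a finite energy Dirichlet wave on $V'$, and equals $\cos(t\sqrt{\Delta_{V'}})u$ by uniqueness.

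The kernels of $f(\sqrt{\Delta_V})$ and $f(\sqrt{\Delta_{V'}})$ are continuous near $(x,x)$, and hence agree there. The same argument with $V'=\R^d$ gives the last claim.
\end{proof}

By locality, $t_f(V,x)$ makes sense for unbounded $V$ as well.

\subsection{Majorants and minorants}
In the rest of this section, $\Omega$ is bounded and satisfies \eqref{Mink} with $d-1<\delta<d$. Set
$$E(\tau)=N_\Omega(\tau^2)-c_d|\Omega|\tau^d .$$
For an even Schwartz function $f$ and $r>0$, the smoothed remainder is
$$D_f(r)=\Tr f(r\sqrt{\Delta_\Omega})-c_dM_d(f)|\Omega|r^{-d}.$$
Rescaling and integration by parts give
\begin{equation}\label{Df}
D_f(r)=r^{-d}\int_{\R^d}t_f(r^{-1}\Omega,r^{-1}x)\,dx=-\int_0^\infty E(s/r)f'(s)\,ds .
\end{equation}

\begin{Lem}\label{major}
For each $R\ge1$ there are $f_R^\pm\in\cF$ with $f_R^-\le\mathbf 1_{[-R,R]}\le f_R^+$, such that
$$\|f_R^\pm\|\ll R^\ell\quad\text{and}\quad M_a(f_R^\pm)=R^a+O_a(R^{a-1})\quad(a\ge1).$$
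\end{Lem}

\begin{proof}
Fix $\phi\in\cF$ with $\phi\ge0$ and $\int\phi=1$. Put $h_R=\mathbf 1_{[-R,R]}*\phi$ and $\phi_1(u)=\int_{|u|}^\infty\phi$. Then
$$|h_R(s)-\mathbf 1_{[-R,R]}(s)|\le\phi_1(s-R)+\phi_1(s+R).$$
The function $\phi_2(u)=\sup_{|v-u|\le1}\phi_1(v)$ is even and rapidly decreasing. A large constant multiple $w$ of $\phi_2*\phi$ therefore belongs to $\cF$ and satisfies $w\ge\phi_1$. Take
$$f_R^\pm(s)=h_R(s)\pm\big(w(s-R)+w(s+R)\big).$$
These differ from $\mathbf 1_{[-R,R]}$ by at most $2w(s-R)+2w(s+R)$, and all claims follow.
\end{proof}

\begin{Prop}\label{sandwich}
For $\tau>0$, $R\ge1$ and $r=R/\tau$, we have
$$D_{f_R^-}(r)-O(\tau^\delta R^{d-1-\delta})\le E(\tau)\le D_{f_R^+}(r)+O(\tau^\delta R^{d-1-\delta}),$$
where the implied constants depend only on $\Omega$. In particular $|E(\tau)|\ll\tau^\delta$ for all $\tau>0$.
\end{Prop}

\begin{proof}
Since $e_\Omega(x,\tau)=r^{-d}e_{r^{-1}\Omega}(r^{-1}x,R)$, Lemma \ref{major} gives, for every $x\in\Omega$,
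\begin{equation}\label{pointwise}
\pm\big(e_\Omega(x,\tau)-c_d\tau^d\big)\le\pm r^{-d}t_{f_R^\pm}(r^{-1}\Omega,r^{-1}x)+O(\tau^d/R).
\end{equation}
Put $\rho(x)=\dist(x,\partial\Omega)$. We first integrate \eqref{pointwise} over $\{\rho\le r\}$. By Lemma \ref{local} this layer carries the whole of the first integral in \eqref{Df}. By \eqref{Mink}, the error term contributes
$$O(r^{d-\delta}\tau^d/R)=O(\tau^\delta R^{d-1-\delta}).$$

If $\rho(x)>r$, we apply \eqref{pointwise} with $\tau\rho(x)\ge1$ in place of $R$, and thus $\rho(x)$ in place of $r$. Both defects vanish, so
$$|e_\Omega(x,\tau)-c_d\tau^d|\ll\tau^{d-1}\rho(x)^{-1}.$$
As $\delta>d-1$, a dyadic decomposition gives
$$\tau^{d-1}\int_{\rho>r}\frac{dx}{\rho(x)}\ll\tau^{d-1}\sum_{k\ge0}(2^kr)^{d-1-\delta}\ll\tau^\delta R^{d-1-\delta}.$$
This proves the first assertion. For the second, take $R=1$ and note that $|D_{f_1^\pm}(r)|\ll r^{-\delta}$ by Lemma \ref{local} and \eqref{Mink}.
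\end{proof}

\begin{Prop}\label{criterion}
Formula \eqref{WB} holds for some $\kappa\in\R$ if and only if $r^\delta D_f(r)$ converges as $r\to0$ for every $f\in\cF$. In that case the limit is $-\kappa M_\delta(f)$, for every even Schwartz function $f$.
\end{Prop}

\begin{proof}
Note that $M_\delta(f)=-\int_0^\infty s^\delta f'(s)ds$. If \eqref{WB} holds, the limit is computed from \eqref{Df} by dominated convergence.

Conversely, suppose that $r^\delta D_f(r)\to L(f)$ for all $f\in\cF$. Fix $f_0\in\cF$ with $M_\delta(f_0)\neq0$. By \eqref{Df} and Fubini's theorem,
$$\int_0^\infty D_f(r/s)f_0'(s)\,ds=\int_0^\infty D_{f_0}(r/s)f'(s)\,ds .$$
Both $r^\delta D_f(r)$ and $r^\delta D_{f_0}(r)$ are bounded on $(0,\infty)$. Multiplying by $r^\delta$ and letting $r\to0$, we get $L(f)M_\delta(f_0)=L(f_0)M_\delta(f)$. Thus $L(f)=-\kappa M_\delta(f)$, with $\kappa$ independent of $f$.

Now Lemma \ref{major} and Proposition \ref{sandwich} show that all limit points of $\tau^{-\delta}E(\tau)$ as $\tau\to\infty$ are equal to $-\kappa+O(R^{-1}+R^{d-1-\delta})$. Let $R\to\infty$.
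\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
For $f_*(s)=e^{-s^2}$ we have $M_\delta(f_*)=b_\delta$, and \eqref{HT} says that $r^\delta D_{f_*}(r)\to-\kappa b_\delta$. So \eqref{WB} implies \eqref{HT}.

For the converse, note that $F(u)=e^{-\delta u}E(e^u)$ is bounded on $\R$. With $r=e^{-v}$, formula \eqref{Df} reads
$$r^\delta D_f(r)=\int_\R F(v+u)K_f(u)\,du,\qquad K_f(u)=-e^{(\delta+1)u}f'(e^u)\in L^1(\R).$$
The Fourier transform of $K_{f_*}$ at $\xi$ is the value of Euler's Gamma function at $1+(\delta-i\xi)/2$, and so has no zeros. By Wiener's Tauberian theorem, convergence for $f_*$ implies that $r^\delta D_f(r)\to-\kappa M_\delta(f)$ for all $f\in\cF$. Apply Proposition \ref{criterion}.
\end{proof}

\subsection{The sign of the second term}
The following capacity argument is of the kind used in \cite{BC,vdB}. Given $A>0$, call an open set $V\ni0$ {\it $A$-clamped} if $\overline{B(0,2)}\setminus V$ carries a probability measure $\sigma$ with $\sigma(B(z,s))\le As^{d-1}$ for all $z$ and $s$.

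\begin{Lem}\label{positive}
Suppose that \eqref{WB} holds. Suppose also that for some $A$ and all small $r$, the set $r^{-1}(\Omega-x)$ is $A$-clamped for all $x$ in a set of volume $\gg r^{d-\delta}$. Then $\kappa>0$.
\end{Lem}

\begin{proof}
Let $V$ be $A$-clamped, and let $K=\operatorname{supp}\sigma$. Let $X_t$ be the Brownian motion with transition density $p_t$, and $t_K$ its hitting time of $K$. Put
$$u(z)=\int_0^{1/2}\!\!\int p_t(z,v)\,d\sigma(v)\,dt .$$
The inner integral is $O(At^{-1/2})$, so $\sup u\ll A$. Also $u\gg1$ on $B(0,1)$.

If $\sigma$ is mollified, $u(0)$ becomes an expected weighted occupation time of a neighborhood of $K$. Applying the strong Markov property and then removing the mollification, we obtain $\mathbb P_0(t_K\le1/2)\gg A^{-1}$. Since $V\subset\R^d\setminus K$, it follows that
$$p_1(0,0)-p_1^V(0,0)\ge\mathbb E_0\big[p_{1-t_K}(X_{t_K},0);\ t_K\le1/2\big]\gg A^{-1}.$$
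The left side is non-negative for every $V$. Rescaling and integrating over $x\in\Omega$ gives
$$(4\pi r^2)^{-d/2}|\Omega|-\Tr e^{-r^2\Delta_\Omega}\gg r^{-\delta}.$$
Now compare with \eqref{HT}.
\end{proof}

\section{The defect as a function of the domain}

Fix a radial $\chi\in C_c^\infty(B(0,1))$ with $\int\chi=1$. For $f\in\cF$ and an open set $V\subset\R^d$, put
$$\Psi_f(V)=\int\chi(z)\,t_f(V,z)\,dz .$$
This is $O(\|f\|)$ and is invariant under rotations of $V$ about $0$. It depends only on $V\cap B(0,2)$, and vanishes if $B(0,2)$ does not meet $\partial V$. By \eqref{Df},
$$D_f(r)=r^{-d}\int\Psi_f(r^{-1}(\Omega-x))\,dx .$$

Suppose that $\Omega=O\cap B$ with $\partial O\subset B$, as in Theorems \ref{main} and \ref{julia}. For small $r$, replacing $\Omega$ by $O$ changes the integrand only within distance $2r$ of the sphere $\partial B$. Hence
\begin{equation}\label{zoom}
D_f(r)=r^{-d}\int_{\R^d}\Psi_f(r^{-1}(O-x))\,dx+O(\|f\|r^{1-d}).
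\end{equation}

\begin{Prop}\label{lip}
Let $H:B(0,5)\to\R^d$ be smooth, with $\|H-\operatorname{id}\|_{C^2}\le\theta$, where $\theta$ is small in terms of $d$. Let $V,V'$ be open sets with $H(V\cap B(0,4))=V'\cap H(B(0,4))$. Then for $f\in\cF$,
$$|\Psi_f(V)-\Psi_f(V')|\ll_d\theta\,\|f\| .$$
\end{Prop}

\begin{proof}
Put $W=V\cap B(0,4)$ and $W'=H(W)$. By locality we may replace $V,V'$ by $W,W'$. Let $j=\det DH$, and let $U:L^2(W')\to L^2(W)$ be the unitary map $u\mapsto j^{1/2}\,u\circ H$. Set $A=\Delta_W$ and $A'=U\Delta_{W'}U^{-1}$. Then
\begin{equation}\label{traces}
\begin{aligned}
\Psi_f(W)&=\Tr\big(\chi f(\sqrt A)\big)-c_dM_d(f)\int_W\chi,\\
\Psi_f(W')&=\Tr\big((\chi\circ H)f(\sqrt{A'})\big)-c_dM_d(f)\int_W(\chi\circ H)\,j .
\end{aligned}
\end{equation}

Both operators have form domain $H_0^1(W)$, and the form of $A'$ is
$$v\mapsto\int_W\big|(DH^t)^{-1}(\nabla v-\tfrac12v\nabla\log j)\big|^2 .$$
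Hence $(1-C\theta)(1+A)\le1+A'\le(1+C\theta)(1+A)$ as forms. Consequently $S=(1+A)^{-1}$ and $S'=(1+A')^{-1}$ satisfy $\|S-S'\|_{\rm op}\ll\theta$.

By comparison with $B(0,5)$, the $k$-th eigenvalues of $A$ and $A'$ are $\gg k^{2/d}$. So $S$ and $S'$ are uniformly bounded in the Schatten class of order $d$. We write $\|\cdot\|_1$ for the trace norm. H\"older's inequality gives
$$\|S^{d+1}-S'^{\,d+1}\|_1\le\sum_{k=0}^d\|S^k(S-S')S'^{\,d-k}\|_1\ll\theta .$$

Define $F$ on $(0,1]$ by $f(\sqrt u)=s^{d+1}F(s)$, where $s=(1+u)^{-1}$. As $f$ is even, our choice of $\|f\|$ ensures that $F$ extends to a $C^2$ function supported in $[-1,2]$, with $C^2$ norm $O(\|f\|)$. By Cauchy--Schwarz, $\int|t\hat F(t)|dt\ll\|f\|$. Since $\|e^{itS}-e^{itS'}\|_{\rm op}\le|t|\,\|S-S'\|_{\rm op}$, we get
$$\|F(S)-F(S')\|_{\rm op}\ll\theta\|f\|.$$
Altogether, $\|f(\sqrt A)-f(\sqrt{A'})\|_1\ll\theta\|f\|$ and $\|f(\sqrt{A'})\|_1\ll\|f\|$. As $\chi\circ H-\chi$ and $j-1$ are $O(\theta)$, the claim follows from \eqref{traces}.
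\end{proof}

\section{Expanding horospheres near the limit set}\label{horo}

In this section and the next, $\G$ is as in Theorem \ref{main}. Let $G$ be the group of orientation preserving M\"obius transformations of $\R^d\cup\{\infty\}$. It acts by isometries on $\bH^{d+1}=\{(x,y):x\in\R^d,\ y>0\}$. Passing to a subgroup of finite index changes neither $\Lambda$ nor the invariance of $O$. By Selberg's lemma we may therefore assume that $\G<G$ is torsion-free.

Put $n_x(z)=z+x$ and $a_y(z)=yz$, and let $M=\operatorname{SO}(d)$ be the group of rotations about $0$. The element $n_xa_y$ takes $(0,1)$ to $(x,y)$, and $\G\ba G/M$ is the unit tangent bundle of $\G\ba\bH^{d+1}$. Because $\infty\notin\Lambda$, the horospheres $\{\G n_xa_yM:x\in\R^d\}$ are closed.

Let $\omega$ be a Patterson--Sullivan measure in Euclidean normalization. This is a non-zero finite measure on $\Lambda$ with $\omega(\gamma Z)=\int_Z|\gamma'|^\delta d\omega$ for $\gamma\in\G$. It is unique up to a scalar, and if $\G$ is convex cocompact one may take $\omega=\mathcal H^\delta|_\Lambda$ \cite{Su1,Su2}.

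Let $m$ be the associated Burger--Roblin measure on $\G\ba G/M$, divided by the total Bowen--Margulis--Sullivan mass. It is a Radon measure with support $\{\G gM:g(\infty)\in\Lambda\}$. Its definition is intrinsic: if $(\G,\omega)$ is replaced by $(h\G h^{-1},h_*(|h'|^\delta\omega))$, then $m$ is replaced by its left translate by $h$.

\begin{Thm}\label{equi}
\begin{enumerate}
\item For $\psi\in C_c(\G\ba G)^M$,
$$\lim_{y\to0}y^{\delta-d}\int_{\R^d}\psi(n_xa_y)\,dx=\omega(\Lambda)\,m(\psi).$$
\item There are $k\in\mathbb N$ and $\eta_0>0$ such that, for smooth $\psi$ supported in a fixed compact set, the error in {\rm(1)} is $O(\mathcal S_k(\psi)y^{\eta_0})$. Here $\mathcal S_k$ is the $L^2$ Sobolev norm of order $k$.
\end{enumerate}
\end{Thm}

Part (1) is proved in \cite{KO} and its appendix by Oh and Shah for $d=2$, and in \cite{OS} in general, following Roblin \cite{Ro}. Part (2) is due to Lee and Oh \cite{LO} for $d=2$, and to Mohammadi and Oh \cite{MO} in general. The Zariski density and the spectral gap assumed in \cite{MO} both hold when $\delta>d-1$.

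If $\psi$ is only Lipschitz, smooth it at scale $\epsilon=y^{\eta_0/(k+1)}$. This changes $\psi$ by $O(\epsilon\|\psi\|_{\rm Lip})$ on a fixed compact set, and the new Sobolev norm is $O(\epsilon^{-k}\|\psi\|_{\rm Lip})$. So with $\eta_1=\eta_0/(k+1)$,
\begin{equation}\label{effective}
y^{\delta-d}\int_{\R^d}\psi(n_xa_y)\,dx=\omega(\Lambda)\,m(\psi)+O(\|\psi\|_{\rm Lip}\,y^{\eta_1})
\end{equation}
for $M$-invariant $\psi$ supported in a fixed compact set.

Our test functions will not have compact support, so we need to control the part of the horosphere that lies in the cusps. Put
$$\Lambda_s=\{x\in\R^d:\dist(x,\Lambda)\le s\}.$$

\begin{Prop}\label{tight}
For every $h\ge0$ there is a compact set $Y_h\subset\G\ba\bH^{d+1}$ such that
$$|\{x\in\Lambda_{2y}:\G(x,y)\notin Y_h\}|\ll e^{-\delta h}y^{d-\delta},$$
uniformly in $h$ and in small $y$. If $\G$ is convex cocompact, the set on the left is empty. In all cases $|\Lambda_{2y}|\ll y^{d-\delta}$.
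\end{Prop}

\begin{proof}
Let $y$ be small and $x\in\Lambda_{2y}$. Join a limit point nearest to $x$ to another limit point at distance at least $\frac12\operatorname{diam}\Lambda$ from it. This geodesic passes within a bounded hyperbolic distance $d_0$ of $(x,y)$. So $(x,y)$ lies in the closed $d_0$-neighborhood $\mathcal C$ of the convex hull of $\Lambda$.

By geometric finiteness \cite{Bow}, there is a $\G$-invariant family of disjoint open horoballs $H_p$, based at the parabolic fixed points $p$, with the following property. For each $h$, the points of $\mathcal C$ which do not lie at depth greater than $h$ in any $H_p$ have compact image $Y_h$ in $\G\ba\bH^{d+1}$. If $\G$ is convex cocompact, the family is empty.

Let $r_p$ be the Euclidean diameter of $H_p$. We claim that
\begin{equation}\label{horoballs}
\#\{p:s\le r_p<2s\}\ll s^{-\delta}\qquad(s>0).
\end{equation}
Disjointness gives $|p-p'|^2\ge r_pr_{p'}$, so only finitely many $r_p$ exceed a given positive number. We may thus assume that $s$ is small. If $s\le r_p<2s$ and $|x-p|<s/2$, then $(x,s/2)$ lies in $\mathcal C\cap H_p$, at depth less than $2$. The balls $B(p,s/2)$ are therefore disjoint, and are contained in $\{x:\G(x,s/2)\in Y_2\}$. This set has volume $O(s^{d-\delta})$ by Theorem \ref{equi}(1), which proves \eqref{horoballs}.

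The point $(x,y)$ lies at depth greater than $h$ in $H_p$ exactly when
$$|x-p|^2<y\,(e^{-h}r_p-y).$$
This requires $r_p>e^hy$, and confines $x$ to a set of volume $O((e^{-h}r_py)^{d/2})$. Since $\delta>d-1\ge d/2$, the total volume is
$$\ll\sum_{s=2^ke^hy,\ k\ge0}s^{-\delta}(e^{-h}sy)^{d/2}\ll e^{-\delta h}y^{d-\delta}.$$
The bound for $|\Lambda_{2y}|$ follows by taking $h=0$ and applying Theorem \ref{equi}(1) to a majorant of $Y_0$.
\end{proof}

\section{Eigenvalue counting for a Kleinian group}

For $f\in\cF$, define a function on $G$ by
$$\psi_f(g)=\Psi_f(g^{-1}O\cap\R^d).$$
It is left $\G$-invariant because $O$ is $\G$-invariant, and right $M$-invariant because $\chi$ is radial. Elements of $G$ at distance $\theta$ from the identity are $O(\theta)$-close to the identity in $C^2(B(0,5))$. So Proposition \ref{lip} gives
\begin{equation}\label{psilip}
\|\psi_f\|_{\rm Lip}\ll\|f\|,
\end{equation}
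where the norm includes the supremum and refers to a left invariant metric on $G$.

Since $(n_xa_r)^{-1}O=r^{-1}(O-x)$, formula \eqref{zoom} becomes
\begin{equation}\label{key}
r^\delta D_f(r)=r^{\delta-d}\int_{\R^d}\psi_f(n_xa_r)\,dx+O(\|f\|r^{\delta-d+1}).
\end{equation}
The integrand vanishes unless $x\in\Lambda_{2r}$.

\begin{proof}[Proof of Theorem \ref{main}]
We have $\partial\Omega\subset\Lambda\cup\partial B$, so \eqref{Mink} holds by Proposition \ref{tight}.

For $h\in\mathbb N$, choose functions $\zeta_h\in C_c(\G\ba\bH^{d+1})$, with values in $[0,1]$ and equal to $1$ on $Y_h$, which increase to $1$. We regard them as functions on $\G\ba G$. Apply Theorem \ref{equi}(1) to $\zeta_h|\psi_f|$ and use $|\Lambda_{2r}|\ll r^{d-\delta}$. This shows that $m(\zeta_h|\psi_f|)$ is bounded in $h$, so $\psi_f$ is $m$-integrable.

By \eqref{key}, Theorem \ref{equi}(1) and Proposition \ref{tight},
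$$\limsup_{r\to0}\big|r^\delta D_f(r)-\omega(\Lambda)\,m(\zeta_h\psi_f)\big|\ll\|f\|e^{-\delta h}.$$
Letting $h\to\infty$, we find that $r^\delta D_f(r)\to\omega(\Lambda)m(\psi_f)$. Proposition \ref{criterion} now yields \eqref{WB}, with
\begin{equation}\label{kappa}
\kappa=-\,\omega(\Lambda)\,\frac{m(\psi_f)}{M_\delta(f)}\qquad\text{for any }f\in\cF\text{ with }M_\delta(f)\ne0 .
\end{equation}

It remains to show that $\kappa>0$. Choose $g_0\in G$ with $g_0(\infty)\in\Lambda$ and $g_0(0)\in O$. After multiplying on the right by some $a_y$, we may assume that $B(0,1)$ meets $g_0^{-1}\Lambda$. The group acts minimally on $\Lambda$, so every non-empty relatively open subset of $\Lambda$ has dimension $\delta>d-1$. By Frostman's lemma, a compact subset of $B(0,1)\cap g_0^{-1}\Lambda$ carries a probability measure $\sigma$ with $\sigma(B(z,s))\ll s^{d-1}$.

Pushing $\sigma$ forward by $g^{-1}g_0$, we see that $g^{-1}O$ is $A$-clamped, with a fixed $A$, for all $g$ in a neighborhood $\mathcal W$ of $g_0$. The same then holds on $\G\mathcal WM$. As $g_0$ lies in the support of $m$, Theorem \ref{equi}(1) gives
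$$|\{x:n_xa_r\in\G\mathcal WM\}|\gg r^{d-\delta}.$$
Each such $x$ lies in $O\cap\Lambda_{2r}$, and hence in $\Omega$ when $r$ is small. Thus $r^{-1}(\Omega-x)$ is $A$-clamped, and Lemma \ref{positive} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Take $\omega=\mathcal H^\delta|_\Lambda$. By \eqref{kappa},
$$\kappa=C\,\mathcal H^\delta(\Lambda),\qquad C=-m(\psi_f)/M_\delta(f).$$
Conjugation by $h$ carries $\omega$ to $h_*(|h'|^\delta\omega)=\mathcal H^\delta|_{h\Lambda}$, and it translates both $m$ and $\psi_f$ by $h$. So it preserves $C$.

Fix a smooth compactly supported $\zeta$ on $\G\ba\bH^{d+1}$ equal to $1$ on $Y_0$. By Proposition \ref{tight}, we may replace $\psi_f$ by $\zeta\psi_f$ in \eqref{key} for small $r$. Put $\eta_2=\min(\eta_1,\delta-d+1)$. Then \eqref{effective} and \eqref{psilip} give, uniformly in $f\in\cF$,
$$r^\delta D_f(r)=-\kappa M_\delta(f)+O(\|f\|r^{\eta_2}),$$
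where the main term is identified by Proposition \ref{criterion}. We take $f=f_R^\pm$ and $r=R/\tau$. Lemma \ref{major} and Proposition \ref{sandwich} yield
$$\tau^{-\delta}E(\tau)=-\kappa+O\big(R^{-1}+R^{d-1-\delta}+R^{\ell}(R/\tau)^{\eta_2}\big).$$
Choosing $R$ to be a sufficiently small positive power of $\tau=\sqrt\lambda$ completes the proof.
\end{proof}

\section{Eigenvalue counting for a hyperbolic rational map}

We keep the notation of Theorem \ref{julia}, and write $J_s$ for the closed $s$-neighborhood of $J$. Note that $\partial O=J$. After replacing $T$ by an iterate, we may assume that $|T'|\ge2$ near $J$. We use the following known facts; see \cite{PU} for the first two.
\begin{enumerate}
\item We have $\delta<2$, and $\mathcal H^\delta(J\cap B(z,s))\asymp s^\delta$ for $z\in J$ and $s\le1$. In particular $|J_s|\asymp s^{2-\delta}$, and \eqref{Mink} holds.
\item There is $\rho_0>0$ such that for $z\in J$, all inverse branches of all $T^n$ are univalent on $B(z,\rho_0)$, with images in the region where $|T'|\ge2$. Koebe's distortion theorem applies to these branches.
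\item For $z\in J$, let $\mathcal N_z(L)$ be the number of pairs $(n,x)$ with $T^nx=z$ and $|(T^n)'(x)|\le L$. Then $\mathcal N_z(L)\ll L^\delta$ uniformly in $z$. For a dense set of $z\in J$, the ratio $\mathcal N_z(L)/L^\delta$ converges as $L\to\infty$.
\end{enumerate}
Fact (3) takes the place of Theorem \ref{equi}. It is Lalley's renewal theorem \cite[Theorem 1]{Lal}, applied to a Markov partition and to points off its boundary. That theorem requires $\log|T'|$ to be non-lattice. As $\delta>1$, the map $T$ is not conjugate to $z^{\pm k}$, and the non-lattice property follows from the prime orbit theorem of Oh and Winter \cite{OW}.

\begin{proof}[Proof of Theorem \ref{julia}]
Fix $f\in\cF$ and put $\psi(x,r)=\Psi_f(r^{-1}(O-x))$. This function is bounded and vanishes unless $x\in J_{2r}$. By Proposition \ref{lip}, it is uniformly Lipschitz in $\log r$.

Fix a small $\theta>0$; implied constants will not depend on $\theta$. For $r<\theta$ and $x\in J_{3r}$, put $s_n=r|(T^n)'(x)|$, and let $n(x)$ be the first $n$ with $s_n>e\theta$. By (2) and induction on $n$, the following statements hold for $n\le n(x)$. The point $T^nx$ lies within $O(s_n)$ of $J$, we have $s_n=O(\theta)$, and the map
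$$w\mapsto\frac{T^n(x+rw)-T^nx}{r\,(T^n)'(x)}$$
is $O(s_n)$-close to the identity in $C^2(B(0,5))$. Since $O$ is completely invariant and $\Psi_f$ is rotation invariant, Proposition \ref{lip} gives
\begin{equation}\label{blowup}
\psi(x,r)=\psi(T^nx,s_n)+O(\theta)\qquad(n\le n(x)).
\end{equation}

Let $\beta$ be a smooth non-increasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $z$ near $J$, set
$$b(z,s)=\beta\Big(\log\frac s\theta\Big)-\beta\Big(\log\frac{s|T'(z)|}\theta\Big)\ge0,\qquad\Phi(z,s)=s^{-2}b(z,s)\psi(z,s),$$
and let $\Phi=0$ elsewhere. Then $\Phi$ is supported where $s\asymp\theta$ and $z\in J_{2e\theta}$. Both $\Phi$ and its Lipschitz constant in $\log s$ are $O(\theta^{-2})$.

The sum $\sum_{n<n(x)}b(T^nx,s_n)$ telescopes to $1$. We average \eqref{blowup} with these weights and integrate over $J_{3r}$. In the $n$-th term we substitute $z=T^nx$, for which $dx=r^2s_n^{-2}dz$. The result is
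\begin{equation}\label{unfold}
r^{-2}\int\psi(x,r)\,dx=\int\sum_{n\ge0}\ \sum_{T^nx=z}\Phi\big(z,r|(T^n)'(x)|\big)\,dz+O(\theta r^{-\delta}).
\end{equation}
No extra terms appear on the right: by (2), each non-zero term has $x\in J_{3r}$ and $n<n(x)$.

Choose a finite $\theta$-dense subset of $J$ at whose points the ratio in (3) converges. Assign to each $z\in J_{2e\theta}$, measurably, a point $z'$ of this subset within $O(\theta)$ of $z$. The inverse branches match the preimages of $z$ with those of $z'$, and the corresponding derivatives differ by factors $1+O(\theta)$. The double sum in \eqref{unfold} has $O((\theta/r)^\delta)$ non-zero terms, so it equals
$$\int_0^\infty\Phi(z,rL)\,d\mathcal N_{z'}(L)+O\big(\theta^{-1}(\theta/r)^\delta\big).$$
Since $|J_{2e\theta}|\ll\theta^{2-\delta}$, the error contributes $O(\theta r^{-\delta})$ to \eqref{unfold}. By (3), the main term multiplied by $r^\delta$ is bounded, and converges as $r\to0$ for each $z$.

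By dominated convergence and \eqref{zoom}, the upper and lower limits of $r^\delta D_f(r)$ differ by $O(\theta)$. As $\theta$ is arbitrary, the limit exists, and \eqref{WB} follows from Proposition \ref{criterion}.

Finally, for $x\in O\cap J_r$, fact (1) shows that $r^{-1}(\Omega-x)$ is $A$-clamped with a fixed $A$. Since $\partial O=J$, compactness and (2) show that every disc $B(z,r)$ with $z\in J$ contains a disc of radius $\gg r$ inside $O$. By (1) there are $\gg r^{-\delta}$ disjoint discs $B(z,r)$ of this kind. Hence $|O\cap J_r|\gg r^{2-\delta}$, and $\kappa>0$ by Lemma \ref{positive}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} T. Bedford and A. M. Fisher. Ratio geometry, rigidity and the scenery process for hyperbolic Cantor sets. {\em Ergodic Theory Dynam. Systems}, 17:531--564, 1997.

\bibitem{vdB} M. van den Berg. Heat content and Brownian motion for some regions with a fractal boundary. {\em Probab. Theory Related Fields}, 100:439--456, 1994.

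\bibitem{Be} M. V. Berry. Distribution of modes in fractal resonators. In {\em Structural Stability in Physics}, pages 51--53. Springer, 1979.

\bibitem{Bow} B. H. Bowditch. Geometrical finiteness for hyperbolic groups. {\em J. Funct. Anal.}, 113:245--317, 1993.

\bibitem{Bo} R. Bowen. Hausdorff dimension of quasi-circles. {\em Publ. Math. IH\'ES}, 50:11--25, 1979.

\bibitem{BC} J. Brossard and R. Carmona. Can one hear the dimension of a fractal? {\em Comm. Math. Phys.}, 104:103--122, 1986.

\bibitem{FLV} J. Fleckinger, M. Levitin, and D. Vassiliev. Heat equation on the triadic von Koch snowflake: asymptotic and numerical analysis. {\em Proc. London Math. Soc.}, 71:372--396, 1995.

\bibitem{FV} J. Fleckinger-Pell\'e and D. Vassiliev. An example of a two-term asymptotics for the ``counting function'' of a fractal drum. {\em Trans. Amer. Math. Soc.}, 337:99--116, 1993.

\bibitem{FL} R. L. Frank and S. Larson. Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains. {\em Invent. Math.}, 2025.

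\bibitem{Iv} V. Ivrii. Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary. {\em Funct. Anal. Appl.}, 14:98--106, 1980.

\bibitem{KO} A. Kontorovich and H. Oh. Apollonian circle packings and closed horospheres on hyperbolic $3$-manifolds. With an appendix by H. Oh and N. Shah. {\em J. Amer. Math. Soc.}, 24:603--648, 2011.

\bibitem{Lal} S. P. Lalley. Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits. {\em Acta Math.}, 163:1--55, 1989.

\bibitem{La1} M. L. Lapidus. Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl--Berry conjecture. {\em Trans. Amer. Math. Soc.}, 325:465--529, 1991.

\bibitem{La2} M. L. Lapidus. Vibrations of fractal drums, the Riemann hypothesis, waves in fractal media, and the Weyl--Berry conjecture. In {\em Ordinary and Partial Differential Equations IV}, Pitman Res. Notes Math. Ser. 289, pages 126--209. Longman, 1993.

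\bibitem{LP1} M. L. Lapidus and C. Pomerance. The Riemann zeta-function and the one-dimensional Weyl--Berry conjecture for fractal drums. {\em Proc. London Math. Soc.}, 66:41--69, 1993.

\bibitem{LP2} M. L. Lapidus and C. Pomerance. Counterexamples to the modified Weyl--Berry conjecture on fractal drums. {\em Math. Proc. Cambridge Philos. Soc.}, 119:167--178, 1996.

\bibitem{LO} M. Lee and H. Oh. Effective circle count for Apollonian packings and closed horospheres. {\em Geom. Funct. Anal.}, 23:580--621, 2013.

\bibitem{LV} M. Levitin and D. Vassiliev. Spectral asymptotics, renewal theorem, and the Berry conjecture for a class of fractals. {\em Proc. London Math. Soc.}, 72:188--214, 1996.

\bibitem{MO} A. Mohammadi and H. Oh. Matrix coefficients, counting and primes for orbits of geometrically finite groups. {\em J. Eur. Math. Soc.}, 17:837--897, 2015.

\bibitem{MV} S. Molchanov and B. Vainberg. On spectral asymptotics for domains with fractal boundaries. {\em Comm. Math. Phys.}, 183:85--117, 1997.

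\bibitem{OS} H. Oh and N. Shah. Equidistribution and counting for orbits of geometrically finite hyperbolic groups. {\em J. Amer. Math. Soc.}, 26:511--562, 2013.

\bibitem{OW} H. Oh and D. Winter. Prime number theorems and holonomies for hyperbolic rational maps. {\em Invent. Math.}, 208:401--440, 2017.

\bibitem{PU} F. Przytycki and M. Urba\'nski. {\em Conformal Fractals: Ergodic Theory Methods}. Cambridge University Press, 2010.

\bibitem{Ro} T. Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. {\em M\'em. Soc. Math. Fr.}, 95, 2003.

\bibitem{Sa} Yu. Safarov. Fourier Tauberian theorems and applications. {\em J. Funct. Anal.}, 185:111--128, 2001.

\bibitem{Se} R. Seeley. A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$. {\em Adv. Math.}, 29:244--269, 1978.

\bibitem{SW} R. S. Strichartz and S. C. Wiese. Spectral properties of Laplacians on snowflake domains and filled Julia sets. {\em Exp. Math.}, 31, 2022.

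\bibitem{Su1} D. Sullivan. The density at infinity of a discrete group of hyperbolic motions. {\em Publ. Math. IH\'ES}, 50:171--202, 1979.

\bibitem{Su2} D. Sullivan. Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups. {\em Acta Math.}, 153:259--277, 1984.

\bibitem{Tu} P. Tukia. The Hausdorff dimension of the limit set of a geometrically finite Kleinian group. {\em Acta Math.}, 152:127--140, 1984.

\bibitem{Zd} A. Zdunik. Parabolic orbifolds and the dimension of the maximal measure for rational maps. {\em Invent. Math.}, 99:627--649, 1990.

\end{thebibliography}
\end{document}
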